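\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Cusps of sums of unitarily invariant matrices]
{Pearcey statistics at the cusps of sums \\ of unitarily invariant matrices \\
via Gelfand-Tsetlin patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\tB}{\widetilde{B}}

\begin{document}

\begin{abstract}
We prove that the eigenvalues of $A+UBU^*$, with $U$ Haar unitary, converge
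to the Pearcey process near a regular cusp of the free convolution. The
matrices $A$ and $B$ are deterministic, and their limiting spectral measures
need not have densities. The proof rests on a max-min formula which expresses
the law of every eigenvalue of the sum through two independent
Gelfand-Tsetlin patterns.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main problem for sums of Hermitian matrices}
Let $A,B$ be Hermitian matrices of size $n$, let $U$ be a Haar unitary matrix,
and let $\nu_1\geq\cdots\geq\nu_n$ be the eigenvalues of
$$X=A+UBU^*.$$
By Voiculescu's theorem \cite{Voi}, the empirical spectral measure $\mu_X$ is
close to the free convolution $\mu_A\boxplus\mu_B$. Its support may have
several components. When two of them touch, the density typically vanishes
like a cubic root. \emph{What do the eigenvalues of $X$ look like near such a
cusp?}

We assume that $A=A_n$ and $B=B_n$ are deterministic, that $\mu_A\to\alpha$ and
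$\mu_B\to\beta$ weakly, and that the spectra converge in Hausdorff distance to
the compact sets $\supp\alpha$ and $\supp\beta$.

The Cauchy transform $G_\mu(z)=\int(z-x)^{-1}d\mu(x)$ has a local inverse
$K_\mu$ at every point of $\R\cup\{\infty\}$ outside $\supp\mu$. A
\emph{regular cusp} is a pair of such points $\omega_\alpha,\omega_\beta$ with
$G_\alpha(\omega_\alpha)=G_\beta(\omega_\beta)=:g_*$, for which
$$K(g):=K_\alpha(g)+K_\beta(g)-1/g$$
is analytic at $g_*$ and satisfies
$$K'(g_*)=K''(g_*)=0,\qquad \kappa:=K'''(g_*)/6>0.$$
The density of $\alpha\boxplus\beta$ then vanishes at $y_*=K(g_*)$ like
$|y-y_*|^{1/3}$. At most one of $\omega_\alpha,\omega_\beta$ is infinite, and
this happens exactly when $g_*=0$.

Let $K_n$ be defined in the same way from $\mu_A,\mu_B$. It converges to $K$
near $g_*$, so $K_n''$ has a unique zero $g_n$ there. We put
$$y_n=K_n(g_n),\qquad \eta_n=\kappa^{1/4}n^{-3/4},\qquad
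\sigma_n=-\sqrt{n/\kappa}\ K_n'(g_n).$$
Positive $\sigma_n$ corresponds to a small gap in $\mu_A\boxplus\mu_B$, and
negative $\sigma_n$ to a small local minimum of the density.

\subsection{The main result for cusps}
The \emph{Pearcey process} with parameter $\sigma\in\R$ \cite{BH,TW} is the
determinantal point process with kernel
\begin{equation}\label{eq:pearcey}
\frac{1}{(2\pi\ii)^2}\int dz\int_{-\ii\infty}^{\ii\infty}dw\
\frac{e^{-w^4/4+\sigma w^2/2-x'w+z^4/4-\sigma z^2/2+xz}}{w-z},
\end{equation}
where $z$ runs from $\pm\infty e^{\ii\pi/4}$ to $0$ and from $0$ to
$\pm\infty e^{-\ii\pi/4}$.

\begin{theorem}\label{thm:main}
Consider a regular cusp such that $\omega_\beta$ is finite and $\supp\alpha$
has at least four points. If $\sigma_n\to\sigma\in\R$, then the point process
$$\big\{(\nu_j-y_n)/\eta_n : 1\leq j\leq n\big\}$$
converges in law to the Pearcey process with parameter $\sigma$.
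\end{theorem}

The roles of $A$ and $B$ can be exchanged. Hence \emph{every} regular cusp is
covered when both supports have at least four points. The proof is given in
Section~\ref{sec:proof}, and the remaining cases are discussed in
Section~\ref{sec:scope}.

\subsection{The max-min formula}
Let $a^{(k)}_1\geq\cdots\geq a^{(k)}_k$ be the eigenvalues of the upper left
$k\times k$ corner of $UAU^*$. This array is the \emph{random pattern} of $A$.
Let $\big(b^{(k)}_j\big)$ be an independent random pattern of $B$. Collins, Lee
and \'Sniady \cite{CLS} found the identity
\begin{equation}\label{eq:cls}
\nu_1\stackrel{\text{dist}}{=}\max_{k+l=n+1}\ a^{(k)}_1+b^{(l)}_1 .
\end{equation}
They used its version for tensor products to deduce a bound, uniform in both
factors, from a bound for a single pattern. We follow the same strategy. A
cusp lies inside the spectrum, so we need \eqref{eq:cls} for all eigenvalues.

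For $x,y\in\R$ and $0\leq k\leq n$ put
$$H_A(x,k)=\#\{j:a^{(k)}_j>x\},\qquad D_y(x,k)=H_A(x,k)+H_B(y-x,n-k).$$
A \emph{route} is a path in $\R\times\{0,\dots,n\}$, made of finitely many
horizontal segments and unit vertical steps, which comes from $x=-\infty$ along
the row $k=n$ and leaves to $x=+\infty$ along the row $k=0$. Define
$$M_y=\max_{\text{routes}}\ \min_{(x,k)\text{ on the route}}D_y(x,k),\qquad
\widehat\nu_i=\sup\{y:M_y\geq i\}.$$

\begin{theorem}\label{thm:maxmin}
For all Hermitian $A,B$ and each $i$, the variables $\nu_i$ and $\widehat\nu_i$
have the same law. In particular, $\#\{i:\nu_i>y\}$ has the law of $M_y$ for all
but countably many $y$.
\end{theorem}

For $i=1$, a route must pass from the region $x<a_1^{(k)}$ to the region
$x>y-b_1^{(n-k')}$ with $|k-k'|\leq1$. This gives back \eqref{eq:cls}.

\subsection{Viewpoint of random matrix theory}
For the model $A+UBU^*$, local laws in the regular bulk and at regular edges are
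due to Bao, Erd\H{o}s and Schnelli \cite{BES1,BES2}. Che and Landon \cite{CL}
proved bulk universality. Edge universality was obtained by Ahn \cite{Ahn} and by
Ji and Park \cite{JP}. Cubic-root singularities of free convolutions were
studied by Moreillon \cite{Mor}.

Pearcey statistics are known for the deformed GUE \cite{BH,TW,CP}, for complex
Wishart matrices \cite{HHN}, and for Wigner-type and correlated matrices
\cite{EKS,EHR}. To our knowledge, the cusp case was open for $A+UBU^*$. This
model has neither a determinantal kernel nor independent entries, and the local
laws quoted above do not reach a cusp, where the subordination equations are
most unstable. Theorem~\ref{thm:maxmin} lets us avoid this stability problem,
because a max-min is $1$-Lipschitz in the supremum norm.

We then compare $X$ with a model having a Gaussian component. The comparison is
inspired by the four moment theorem of Tao and Vu \cite{TV}, but here we match
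moments of the \emph{spectrum} of $A$, seen from the point $\omega_\alpha$.

\subsection{Organization of the paper}
Section~\ref{sec:free} collects notation and facts on free convolution.
Section~\ref{sec:patterns} proves Theorem~\ref{thm:maxmin}. In
Section~\ref{sec:rows} we estimate a single pattern and transfer the estimate to
the sum. Section~\ref{sec:moments} contains the comparison, and
Section~\ref{sec:proof} the proof of the main theorem. Section~\ref{sec:scope}
gives an example and delimits the result.

\section{Free convolution near a cusp}\label{sec:free}

\subsection{Notation and standard facts}
An event has \emph{overwhelming probability} if it fails with probability
$O(n^{-D})$ for every $D$. We write $Y\prec Z$ if, for every $\epsilon>0$, we have
$|Y|\leq n^\epsilon Z$ with overwhelming probability. The constants $c,C>0$ do not
depend on $n$. The Kolmogorov distance is denoted by $d_K$. We use three facts.

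\begin{enumerate}
\item[(F1)] \cite{Bia98,BB07} For $z\in\C^+$ the system
$G_\mu(\omega_1)=G_{\mu'}(\omega_2)=g$, $\omega_1+\omega_2-1/g=z$ has a unique
solution with $\omega_1,\omega_2\in\C^+$, and $g=G_{\mu\boxplus\mu'}(z)$. If $a,b$
are free with laws $\mu,\mu'$, the conditional expectation of $(z-a-b)^{-1}$ onto
the algebra of $a$ is $(\omega_1-a)^{-1}$.
\item[(F2)] \cite{BV} $d_K(\mu\boxplus\mu',\mu\boxplus\mu'')\leq d_K(\mu',\mu'')$.
\item[(F3)] \cite{CM} If $\mu_A\to\alpha$, $\mu_B\to\beta$ and the spectra converge
to the supports, then the spectrum of $X$ converges in probability to
$\supp(\alpha\boxplus\beta)$.
\end{enumerate}

\subsection{Admissible spectra}
We work under the hypotheses of Theorem~\ref{thm:main}. After translating $A$ we
may assume $0\in\supp\alpha$. Then $h_*=1/\omega_\alpha$ is finite. Fix a compact
neighbourhood $\I$ of $\supp\alpha$ on which $1-h_*x\neq0$. For a probability
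measure $\mu$ on $\I$, and $h$ near $h_*$, put
$$\psi_\mu(h)=\int\frac{x\,d\mu(x)}{1-hx},\qquad
\Gamma_\mu(h)=G_\mu(1/h)=h\big(1+h\psi_\mu(h)\big).$$
For real $h$ we have $\Gamma_\mu'(h)=\int(1-hx)^{-2}d\mu\geq c$. Thus $\Gamma_\mu$
is invertible near $h_*$, uniformly in $\mu$. The function $R_\mu(g)=K_\mu(g)-1/g$
is given by
\begin{equation}\label{eq:R}
R_\mu\big(\Gamma_\mu(h)\big)=\frac{\psi_\mu(h)}{1+h\psi_\mu(h)}.
\end{equation}
Since $\omega_\beta$ is finite, $1+h_*\psi_\alpha(h_*)\neq0$: this number is
$\omega_\alpha g_*$ if $g_*\neq0$, and $1$ otherwise. In subscripts we abbreviate an
empirical measure by its matrix or by its vector of eigenvalues. For example,
$K_n=R_A+K_B$.

Define $h_n\to h_*$ by $\Gamma_A(h_n)=g_n$, and put
$$\xi(x)=\frac{x}{1-h_nx},\qquad p_q(\mu)=\int\xi(x)^q\,d\mu(x).$$
Then $\psi_\mu(h)=\sum_{q\geq1}p_q(\mu)(h-h_n)^{q-1}$. If
$|p_q(\mu)-p_q(\mu_A)|\leq\delta$ for $q\leq4$, with $\delta$ small, then
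\eqref{eq:R} shows that on a fixed disc
\begin{equation}\label{eq:jets}
R_\mu(g)=R_A(g)+O\big(\delta+|g-g_n|^4\big).
\end{equation}
We call $a\in\I^n$ \emph{admissible} if its empirical measure $\mu_a$ satisfies this
hypothesis with $\delta=2n^{-9/10}$.

\begin{lemma}\label{lem:cubic}
There is $\eta_*>0$ such that, for admissible $a$, for $\eta_n\leq\eta\leq\eta_*$
and for $z=y_n+\ii\eta$, the solution in \emph{(F1)} for $\mu_a,\mu_B$ satisfies
$$|g-g_n|+|1/\omega_1-h_n|\leq C\eta^{1/3}.$$
\end{lemma}
\begin{proof}
By \eqref{eq:jets},
$$(R_a+K_B)(g_n+u)=y_n+\tfrac16K_n'''(g_n)u^3
+O\big(n^{-1/2}|u|+|u|^4+n^{-9/10}\big).$$
Take $C_1$ large and then $\eta_*$ small. On the circle $|u|=C_1\eta^{1/3}$ the
cubic term dominates the sum of $\eta$ and the error. Switch the error on
linearly in the equation $(R_a+K_B)(g_n+u)=z$. No root crosses the circle. No
root crosses the real axis either, since the left side is real there. As for
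the pure cubic, there is therefore exactly one root in the lower half-disc. It
solves the system in (F1), with $1/\omega_1=\Gamma_a^{-1}(g_n+u)$.
\end{proof}

\section{Sums of matrices and Gelfand-Tsetlin patterns}\label{sec:patterns}

In this section $A,B$ are arbitrary, with eigenvalues $a_i$ and $b_j$. Let
$\varphi_z(x)=zx^{n-1}$ for $x>0$ and $\varphi_z(x)=x^{n-1}$ for $x\leq0$. We show
that both counts in Theorem~\ref{thm:maxmin} have the generating function
$$F(z)=\frac{\det[\varphi_z(a_i+b_j-y)]}{\det[\varphi_1(a_i+b_j-y)]}.$$

\subsection{Counting eigenvalues}
The next lemma is a two-sided relative of formulas in \cite{GR,KR}.

\begin{lemma}\label{lem:matrix}
Fix $y$ and distinct $b_j$. For almost every $a$ we have
$\E\,z^{\#\{i:\nu_i>y\}}=F(z)$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the Vandermonde determinant. The Harish-Chandra formula reads
$$\phi_s(A):=\E\,e^{\ii\tr(\diag(s)UAU^*)}
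=c_n\frac{\det[e^{\ii s_la_j}]}{\Delta(\ii s)\Delta(a)},$$
and invariance gives $\E\,\phi_s(X)=\phi_s(A)\phi_s(B)$. For a Schwartz function
$w(x)=\int\widehat w(s)e^{\ii sx}ds$, Andr\'eief's identity yields
$$\frac{\det[w^{(j-1)}(\nu_i)]}{\Delta(\nu)}=\frac1{n!\,c_n}\int_{\R^n}
\Delta(\ii s)^2\phi_s(X)\prod_l\widehat w(s_l)\,ds.$$
Take expectations and apply Andr\'eief's identity again:
\begin{equation}\label{eq:andreief}
\E\,\frac{\det[w^{(j-1)}(\nu_i)]}{\Delta(\nu)}
=c_n\frac{\det[w(a_i+b_j)]}{\Delta(a)\Delta(b)}.
\end{equation}
By Weyl's integration formula, $1/|\Delta(\nu)|$ is locally integrable on the
space of Hermitian matrices. Hence, for almost every $a$, it has finite
expectation and $\det(X-y)\neq0$ almost surely. Mollification and dominated
convergence now extend \eqref{eq:andreief} to $w(x)=\varphi_z(x-y)$, whose
derivatives up to order $n-1$ are locally bounded. For this $w$ the left side is
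a nonzero constant times $\E\,z^{\#\{i:\nu_i>y\}}$. Divide by the case $z=1$.
\end{proof}

\subsection{Superposition of two patterns}
When the $a_i$ are distinct, the random pattern is uniform among the interlacing
arrays with top row $a$ \cite{Bar}. The recolouring argument below is the one
behind Temperley-Lieb immanants \cite{RS} and double-dimer pairings \cite{KW}.

\begin{lemma}\label{lem:paths}
If the $a_i$ are distinct, the $b_j$ are distinct, and $a_i+b_j\neq y$ for all
$i,j$, then $\E\,z^{M_y}=F(z)$.
\end{lemma}
\begin{proof}
\emph{The network.} Draw $n$ horizontal lanes $[-\ell,\ell]\times\{1,\dots,n\}$,
with $\ell$ large. A path moves to the right and jumps one lane up at finitely
many times. The sources are the left ends of the lanes (the set $L$) and the
points $c_j=y-b_j$, where a path enters lane $1$ from below (the set $S$). The
sinks are the points $a_i$, where a path leaves lane $n$ upwards (the set $T$),
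and the right ends of the lanes (the set $R$). Starting at the upper left
corner, number the sources counterclockwise and the sinks clockwise.

Paths are \emph{disjoint} if they never share a lane at the same time. In a
disjoint family from $L$ to $T$, the jump times from lane $k$ to lane $k+1$ form
the row $a^{(k)}$ of a pattern. In a disjoint family from $S$ to $R$, they form
$y-b^{(n-k)}$. Both correspondences are bijections which preserve volume.

Let $J$ be the upper shift matrix. For $u<v$, the paths from lane $p$ at time $u$
to lane $p'$ at time $v$ have volume $(e^{(v-u)J})_{pp'}$. Let $P$ be the matrix of
these volumes, from sources to sinks. The group law for $e^{uJ}$ shows that
$P_{SR}P_{LR}^{-1}P_{LT}$ has entries $(a_i-c_j)^{n-1}/(n-1)!$. The block $P_{ST}$
has the same entries when $a_i>c_j$, and zeros otherwise. Taking a Schur
complement gives
\begin{equation}\label{eq:block}
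Z(q):=\det\begin{pmatrix}P_{LT}&qP_{LR}\\P_{ST}&P_{SR}\end{pmatrix}
=Z(0)\,F(1-q).
\end{equation}

\emph{Strands.} Expand $Z(q)$ along the columns $T$. Then apply the
Lindstr\"om-Gessel-Viennot lemma, whose proof by exchanging tails is unchanged in
continuous time. We find that $Z(q)$ is an integral over sets $V$ of $n$ sources,
over disjoint \emph{red} families from $V$ to $T$, and over disjoint \emph{blue}
families from $V^c$ to $R$. The weight is $q^{|L\setminus V|}$ times the sign
$(-1)^{\sum_{v\in V}v-n(n+1)/2}$.

Superimpose the two families and forget the colours. Almost surely all jump
times are distinct. At either end of a jump, exactly one of the two adjacent
lane segments is covered once. So the part covered once consists of disjoint
loops, and of \emph{strands} which pair the $4n$ sources and sinks. Orient red
pieces forwards and blue pieces backwards. Colourings of the picture then
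correspond to orientations of its loops and strands. A strand from a source to
a sink has ends of equal colour, and any other strand has ends of opposite
colours. The colours of the sinks are prescribed, so only the loops and the
source-source strands can be reversed.

By planarity, the two ends of a source-source strand have indices of opposite
parity, so reversing it changes the sign. If both ends lie in $L$, or both in
$S$, the power of $q$ does not change and the picture contributes zero.

Suppose instead that all source-source strands join $L$ to $S$, and let $r$ be
their number. They are nested around the lower left corner. There are also $r$
sink-sink strands, each joining $T$ to $R$. By planarity, the other $n-r$ sources
in $L$ are joined to $T$. Hence the picture has colourings with $V=L$, and
reversing any of the $r$ strands multiplies the weight by $-q$. Conversely, every
picture with $V=L$ is of this type. Therefore $Z(q)=Z(0)\,\E(1-q)^r$, where the
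expectation is over two independent uniform patterns.

\emph{The number $r$ equals $M_y$.} Take $V=L$. Then $D_y(x,k)$ counts, at time $x$,
the red paths in lanes $\leq k$ and the blue paths in lanes $>k$. View it as a
function on the band between lanes $k$ and $k+1$. It is locally constant off the
loops and strands, hence constant along each side of a strand. On the left
boundary it equals $k$.

If $r<n$, the strand starting in lane $r+1$ ends in $T$ and separates the two ends
of any route. On its lower side $D_y=r$, so $M_y\leq r$. If $r\geq1$, go down the
left boundary, follow the upper side of the strand starting in lane $r$, and
continue along the bottom, where $D_y$ is nondecreasing. This route shows
$M_y\geq r$. The two bounds are trivial for $r=n$ and $r=0$ respectively. Now
compare with \eqref{eq:block}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:maxmin}}
Fix distinct $b_j$. By the two lemmas and Fubini's theorem, for almost every $a$
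the events $\{\nu_i>y\}$ and $\{M_y\geq i\}$ have equal probability for almost every
$y$. Since $M_y$ is nonincreasing in $y$, the variables $\nu_i$ and $\widehat\nu_i$
have the same law. If the entries of the two patterns move by at most $\delta$,
then translating routes shows that $\widehat\nu_i$ moves by at most $2\delta$. So
both laws are continuous in $(A,B)$, and they agree everywhere. \qed

\section{The rows of a random pattern}\label{sec:rows}

Here too $A,B$ are arbitrary. As $N\to\infty$, the function
$H_{A\otimes I_N}(x,Nk)/N$ converges in probability, at continuity points, to
$\overline H_A(x,k):=\rho_k((x,\infty))$. The measure $\rho_k$ has mass $k$ and is the
\emph{free compression} of $\mu_A$ \cite{Voi,NS}. Put $\mathsf g_0(z)=\sum_i(z-a_i)^{-1}$.
By \cite{NS,BB04}, there is an analytic map $z\mapsto\omega$ of $\C^+$ into itself,
with $\omega/z\to n/k$ as $z\to\ii\infty$, such that
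\begin{equation}\label{eq:compression}
z=\omega-(n-k)/\mathsf g_0(\omega),\qquad G_{\rho_k}(z)=\mathsf g_0(\omega).
\end{equation}

\begin{proposition}\label{prop:rows}
We have $\sup_{x,k}|H_A(x,k)-\overline H_A(x,k)|\prec1$, uniformly in $A$.
\end{proposition}

We postpone the proof to Section~\ref{subsec:rows} and first pass to the sum.

\subsection{From one pattern to the sum}
\begin{corollary}\label{cor:sum}
We have $d_K(\mu_X,\mu_A\boxplus\mu_B)\prec1/n$, uniformly in $A,B$. Consequently,
$|G_X(z)-G_{\mu_A\boxplus\mu_B}(z)|\prec1/(n\Im z)$, simultaneously for all $z\in\C^+$.
\end{corollary}
\begin{proof}
Let $\overline M_y$ be the max-min value of
$\overline H_A(x,k)+\overline H_B(y-x,n-k)$. By Proposition~\ref{prop:rows},
$|M_y-\overline M_y|\prec1$.

Now apply the proposition to $A\otimes I_N$ and $B\otimes I_N$, with $n$ fixed and
$N\to\infty$. On the rows $Nk$ their function $D_y$ is
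$N\overline H_A(x,k)+N\overline H_B(y-x,n-k)+o(N)$. Between consecutive rows it changes
by at most $1$. Routes can be transferred between the two grids by subdividing
vertical steps, or by rounding rows down. So their max-min value $M_y^{(N)}$
satisfies $|M^{(N)}_y/N-\overline M_y|\leq1+o(1)$ with probability tending to one.

By Theorem~\ref{thm:maxmin} and Voiculescu's theorem, $M_y^{(N)}/N$ tends in
probability to $n(\mu_A\boxplus\mu_B)((y,\infty))$, for all but countably many $y$.
Another application of Theorem~\ref{thm:maxmin} gives the estimate at each such $y$.
By monotonicity, the supremum over $y$ is controlled, up to $1/n$, by the one-sided
limits at $n+1$ quantiles. A union bound proves the first claim, and integration
by parts gives the second.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rows}}\label{subsec:rows}
We remove one dimension at a time and follow a characteristic, as is done for
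Dyson Brownian motion in \cite{HL}. Put $L=\log^2n$. By the quantile argument above,
it suffices to prove $|H_A-\overline H_A|\leq3L$, with overwhelming probability, at one
point $(x,k)$ such that $k>L$ and $\rho_k(\{x\})=0$.

\emph{The characteristic.} Choose $z=x+\ii\eta$ with $\eta|\Im G_{\rho_k}(z)|=L$; this
quantity increases from $0$ to $k$ with $\eta$. Take $\omega$ from
\eqref{eq:compression} and put
$$J=n-k,\quad \gamma=\frac1{\mathsf g_0(\omega)},\quad z_j=\omega-j\gamma,\quad
s=\frac{\Im\gamma}{|\gamma|},\quad r_j=\frac{\Im z_j}{\Im\gamma}.$$
Then $z_J=z$, $r_{j+1}=r_j-1$ and $r_Js^2=L$. Let $\lambda_i$ be the eigenvalues of the
corner of size $n-j$. Define $\mathsf g_j(u)=\sum_i(u-\lambda_i)^{-1}$ and
$\Theta_j=\sum_i\arg(z_j-\lambda_i)$, and
$$\varepsilon_j=\gamma\mathsf g_j(z_j)-1,\qquad Z_j=r_js\varepsilon_j,\qquad
Y_j=\Theta_j-\Theta_0+j\arg\gamma.$$
The vector $V_j=(Z_j,Y_j)\in\R^3$ starts at $0$. We claim that, for a small constant
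$c$, we have $|V_j|\leq cL$ for all $j\leq J$ with overwhelming probability.

\emph{One step.} Suppose $j<J$ and $|V_j|\leq cL$. We drop the index $j$ and mark the
next step by a prime. We have $|\varepsilon|\leq cs$. Put $v_i=\gamma/(z_j-\lambda_i)$ and
$w_i=\gamma/(z_{j+1}-\lambda_i)=v_i/(1-v_i)$. Then
$$|v_i|\leq\frac1{rs}\leq\frac1L,\qquad\sum v_i=1+\varepsilon,\qquad
\sum|v_i|^2=\frac{|\gamma|^2|\Im \mathsf g_j(z_j)|}{\Im z_j}\leq\frac{1+|\varepsilon|/s}{r}.$$
By Cramer's rule, the ratio of the next characteristic polynomial to the present
one is $\sum E_i(u-\lambda_i)^{-1}/\sum E_i$. The $E_i$ are standard exponential
variables, independent of each other and of the past. Put
$$Q=\sum w_i^2,\qquad\zeta=\sum(E_i-1)w_i,\qquad\chi=rs\sum(E_i-1)w_i^2.$$
In $\zeta$ and $\chi$ the coefficients are $O(1/L)$, and their squares sum to $O(1/r)$.
By Bernstein's inequality the step is \emph{good}, meaning $|\zeta|,|\chi|\leq1/4$, with
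overwhelming probability.

Write $\sum E_iw_i=1+\delta$, so that $\delta=\varepsilon+\zeta+O(1/r)$. Using
$w_i-v_i=w_i^2-v_iw_i^2$, we obtain on a good step
\begin{align*}
\varepsilon'&=\varepsilon+Q-\sum v_iw_i^2-\frac{Q+\chi/(rs)}{1+\delta},\\
Y'&=Y+\sum\arg(1-v_i)+\arg(1+\delta).
\end{align*}
With $e=1/r+|\varepsilon|^2+|\zeta|^2+|\chi|^2$, Taylor expansion gives
$$Z'=\Big(1-\frac1r\Big)\big((1+Q)Z+rsQ\zeta-\chi\big)+O(e),\qquad
Y'=Y+\Im\zeta+O(e).$$
Moreover $|Q|\leq(1+|\varepsilon|/s)(1+C/(rs))/r$, which implies
$$(1-1/r)|1+Q||Z|\leq|Z|+O(|\varepsilon|^2+1/r).$$
Thus $V'=\widetilde V+\ell+O(e)$. Here $\widetilde V$ is determined by the past and
$|\widetilde V|\leq|V|$, while $\ell$ is linear in $(\zeta,\chi)$ with bounded coefficients
determined by the past. All constants are independent of $c\leq1/100$.

\emph{Summing the steps.} The function $\Psi(V)=\sqrt{1+|V|^2}$ has gradient and Hessian
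bounded by $1$. On a good step, therefore,
$$e^{\Psi(V')-\Psi(V)}\leq e^{C/r+C|\varepsilon|^2}
\big(1+\nabla\Psi(\widetilde V)\cdot\ell+C|\zeta|^2+C|\chi|^2\big).$$
For large $C$ the last factor is nonnegative everywhere, and its conditional mean
is at most $1+C'/r$. Stop at the first bad step or when $|V_j|>cL$. Before that time,
$$\sum1/r_j\leq\log n,\qquad\sum|\varepsilon_j|^2\leq c^2L^2/(r_Js^2)=c^2L.$$
By Markov's inequality, $|V_j|$ exceeds $cL$ before a bad step with probability at
most $Cn^Ce^{-cL+Cc^2L}$. This proves the claim for small $c$.

\emph{Back to counting.} For real $\lambda\neq x$ we have
$$\Big|\arg(z-\lambda)-\eta\Re\frac1{z-\lambda}-\pi1_{\lambda>x}\Big|
\leq\pi\eta\Big|\Im\frac1{z-\lambda}\Big|,$$
because $0\leq\theta-\sin\theta\cos\theta\leq\pi\sin^2\theta$ on $[0,\pi/2]$. It also holds for
$\lambda=x$. Sum it over the row $k$, and integrate it against $\rho_k$.

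By \eqref{eq:compression}, the function $\sum\log(\omega-a_i)-J\log\gamma$ has derivative
$G_{\rho_k}(z)$ in $z$. Comparing at $\ii\infty$, we get
$\int\arg(z-\lambda)\,d\rho_k=\Theta_0-J\arg\gamma$. Also
$\eta|\mathsf g_J(z)-G_{\rho_k}(z)|=|Z_J|$. Hence
$$|H_A-\overline H_A|\leq(|Y_J|+|Z_J|)/\pi+2L+|Z_J|\leq3L. \qed$$

\section{Changing the spectrum of one summand}\label{sec:moments}

We return to the setting of Theorem~\ref{thm:main}. Fix a real $f\in C_c^\infty(\R)$.
For $a\in\I^n$, let $\nu_j$ be the eigenvalues of $\diag(a)+UBU^*$, and put
$$\mathcal L(a)=\E\exp\Big(\ii\sum_jf\big((\nu_j-y_n)/\eta_n\big)\Big).$$

\begin{proposition}\label{prop:four}
Let $a$ be the spectrum of $A$. There is $\delta>0$ such that
$\mathcal L(\tilde a)-\mathcal L(a)\to0$, uniformly over all $\tilde a$ with
$$\max_i|\tilde a_i-a_i|\leq\delta,\qquad
|p_q(\mu_{\tilde a})-p_q(\mu_a)|\leq n^{-9/10}\quad(1\leq q\leq4).$$
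\end{proposition}

The proof is in Section~\ref{subsec:four}. It needs an estimate for the entries of
the resolvent.

\subsection{The resolvent at the cusp}
Let $a$ be any admissible vector. Put $\tB=UBU^*$, $\G=(z-\diag(a)-\tB)^{-1}$ and
$$\Lambda(z)=\max_{i,j}\Big|\G_{ij}(z)-\frac{\delta_{ij}h_n}{1-h_na_i}\Big|.$$
Since $h_n$ is real, $|\Im\G_{ii}|\leq\Lambda$. Let $z_0=y_n+\ii\eta$, $|z-z_0|\leq C\eta$ and
$\Im z\geq\theta\eta$, with $\theta\leq1$. Then $|z_0-\nu|\leq C'|z-\nu|/\theta$ for real $\nu$. The
spectral theorem and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:down}
\Lambda(z)\leq C''\Lambda(z_0)/\theta.
\end{equation}

\begin{lemma}\label{lem:entries}
We have $\Lambda(y_n+\ii\eta_n)\prec n^{-1/4}$, uniformly in admissible $a$.
\end{lemma}
\begin{proof}
We use the identity of Pastur and Vasilchuk \cite{PV} with a recursive moment
estimate, as in \cite{BES1}. Let $z=y_n+\ii\eta$ with $\eta_n\leq\eta\leq\eta_*$. Put
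$$m=\tfrac1n\tr\G,\qquad s=1+\tfrac1n\tr(\diag(a)\G),\qquad
P_{ij}=(s-ma_i)\G_{ij}-m\delta_{ij},$$
and $\Pi=\max|P_{ij}|$. Corollary~\ref{cor:sum} and Lemma~\ref{lem:cubic} give
\begin{equation}\label{eq:average}
|m-g_n|\leq C\eta^{1/3}+Y,\qquad Y\prec1/(n\eta).
\end{equation}

\emph{Fluctuations.} Let $\partial_{ki}$ be the derivation with
$\partial_{ki}\tB=[E_{ki},\tB]$, where $E_{ki}$ is a matrix unit. By invariance of Haar
measure, $\E\,\partial_{ki}F=0$ for smooth $F$. We have $\partial_{ki}\G=\G[E_{ki},\tB]\G$ and
$\tB\G=(z-\diag(a))\G-1$. It follows that
$$\sum_k\partial_{ki}\G_{kj}=nP_{ij},\qquad
\partial_{ki}\G_{ij}=\G_{ik}(\tB\G)_{ij}-(\G\tB)_{ik}\G_{ij},$$
$$n\,\partial_{ki}m=[\tB,\G^2]_{ik},\qquad
n\,\partial_{ki}s=[\tB,\G\diag(a)\G]_{ik}.$$
The same rules apply to $\G^*$. The $l$-th row and column of $\G$ have squared norm
$|\Im\G_{ll}|/\eta\leq\Lambda/\eta$. Also $\|\G\|\leq1/\eta\leq n$. Hence the vectors
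$(\partial_{ki}P_{ij})_k$ and $(\partial_{ki}\overline{P_{ij}})_k$ have norm at most
$C(1+\Lambda)^2(1+\Lambda/\eta)^{1/2}$. Integration by parts yields
$$\E|P_{ij}|^{2p}\leq C_p\,\E\Big[\frac{(1+\Lambda)^2(\eta+\Lambda)}{n\eta}
|P_{ij}|^{2p-2}\Big].$$
By H\"older's inequality, for deterministic $\lambda\geq\eta$,
\begin{equation}\label{eq:fluct}
\Lambda\prec\lambda\quad\Longrightarrow\quad\Pi\prec(1+\lambda)\sqrt{\lambda/(n\eta)}.
\end{equation}

\emph{Stability.} Suppose $\Lambda\leq c_0$, a small constant. Then
$s=1+h_n\psi_a(h_n)+O(\Lambda)$ is bounded away from zero, and $h:=m/s=h_n+O(\Lambda)$. By the
definition of $P_{ij}$,
\begin{equation}\label{eq:solve}
\G_{ij}=\frac{\delta_{ij}h}{1-ha_i}+O(\Pi).
\end{equation}
Averaging the diagonal gives $m=\Gamma_a(h)+O(\Pi)$. As $\Gamma_a$ is uniformly invertible,
\begin{equation}\label{eq:stable}
\Lambda\leq c_0\quad\Longrightarrow\quad\Lambda\leq C\big(|m-g_n|+\Pi+n^{-9/10}\big).
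\end{equation}

\emph{Descent.} At the fixed height $\eta_*$ we have $\Pi\prec n^{-1/2}$. Voiculescu's
theorem, concentration of Haar measure and (F1) give $m=g+o(1)$ and
$s=\omega_1g+o(1)$ there, with overwhelming probability. This is uniform in $a$, by
compactness of the set of measures on $\I$. Lemma~\ref{lem:cubic} shows that
\eqref{eq:solve} applies and gives $\Lambda\leq C\eta_*^{1/3}+o(1)$. Decrease $\eta_*$ so that
this bound, and the term $C\eta_*^{1/3}$ which \eqref{eq:average} contributes to
\eqref{eq:stable}, are below $c_0/2$.

Suppose $\Lambda\leq c_0$ at a height $\eta$ with overwhelming probability. For
$\eta'\geq\eta_n$ in $[n^{-1/100}\eta,\eta]$, \eqref{eq:down} and \eqref{eq:fluct} give
$\Pi\prec n^{-1/10}$. A polynomially fine net makes this simultaneous in $\eta'$. By
\eqref{eq:average}, \eqref{eq:stable} and continuity, $\Lambda$ stays below $c_0$ on this
interval. We reach $\eta_n$ in boundedly many steps.

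At $\eta_n$, the three estimates show that $\Lambda\prec\lambda$, with $n^{-1/4}\leq\lambda\leq1$,
implies $\Lambda\prec(\lambda n^{-1/4})^{1/2}$. Iterate, starting from $\lambda=1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:four}}\label{subsec:four}
\emph{A path.} Use the coordinates $\xi_i=\xi(a_i)$. For $c\in\R^4$ let
$$T_c(\xi)=\xi+c_0+c_1\xi+c_2\xi^2+c_3\xi^3.$$
The Jacobian of $c\mapsto(p_1,\dots,p_4)$ at $c=0$ is the matrix $(q\,p_{q-1+l})$, with
$1\leq q\leq4$ and $0\leq l\leq3$. It is uniformly invertible, because $\supp\alpha$ has at
least four points. For small $\delta$, the implicit function theorem gives $c(u)$, with
$c(0)=c(1)=0$, such that $p_1,\dots,p_4$ are affine in $u$ along
$$\xi_i(u)=T_{c(u)}\big((1-u)\xi_i+u\tilde\xi_i\big),\qquad0\leq u\leq1.$$
This path joins $a$ to $\tilde a$ through admissible vectors, and
$|\dot\xi_i|\leq C$, $|\dot p_q|\leq n^{-9/10}$.

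\emph{Smoothing.} Put $\theta=n^{-1/100}$, $z(x)=y_n+\eta_n(x+\ii\theta)$ and
$$Y=\frac1\pi\int f'(x)\sum_j\arg\big(z(x)-\nu_j\big)\,dx.$$
This is the linear statistic of $f$ convolved with the Poisson kernel of width
$\theta$. The convolution changes $f(x)$ by $O(\theta/(1+x^2))$. So $Y$ differs from the
statistic of $f$ by at most $C\theta n\eta_n\Lambda(y_n+\ii\eta_n)\prec\theta$. It therefore suffices
to treat $\Phi=\E\,e^{\ii Y}$.

\emph{Nine eigenvalues at a time.} Fix a point of the path and a set $I$ of nine
indices. Let $X^0$ be the model in which the $a_i$ with $i\in I$ are replaced by $0$.
The new vector is still admissible. Write the $I\times I$ block of its resolvent as
$h_n+\mathcal E(z)$. By Lemma~\ref{lem:entries} and \eqref{eq:down}, the event
$$\Omega=\big\{\|\mathcal E(z(x))\|\leq\tau\text{ for all $x$ in the convex hull of }
\supp f\big\},\qquad\tau=n^{-23/100},$$
has overwhelming probability. With $\Xi=\diag(\xi_i)_{i\in I}$,
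$$\frac{\det(z-X)}{\det(z-X^0)}=\det\big(1-\Xi\,\mathcal E(z)\big)\prod_{i\in I}(1-h_na_i).$$
Constants disappear from $Y$ because $\int f'=0$. So, on $\Omega$,
$$Y(X)=Y(X^0)-\frac1\pi\sum_{q\geq1}\frac1q\int f'(x)\,
\Im\tr\big(\Xi\,\mathcal E(z(x))\big)^q\,dx.$$
Hence $\E[1_\Omega e^{\ii Y}]$ is a power series in $(\xi_i)_{i\in I}$ whose part of degree $q$
has coefficients $O((C\tau)^q)$. Each part is a \emph{symmetric} polynomial, since
$\Omega$ and the law of $X^0$ are invariant under permutations of $I$.

Express the parts of degree at most $4$ through power sums, and differentiate. The
complement of $\Omega$ is negligible, as $|\partial Y/\partial\xi_i|\leq C/(\theta\eta_n)$. We obtain
$\gamma\in\C^4$ such that, for all $i\in I$,
\begin{equation}\label{eq:helly}
\Big|\frac{\partial\Phi}{\partial\xi_i}-\sum_{q=1}^4\gamma_q\xi_i^{q-1}\Big|\leq C\tau^5,
\qquad|\gamma_q|\leq C\tau^q.
\end{equation}
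For each $i$, these conditions define a convex set of vectors $\gamma\in\R^8$. We have
shown that any nine of these sets intersect. By Helly's theorem, a single $\gamma$
works for all $i\leq n$. Therefore
$$\frac{d\Phi}{du}=\sum_{q=1}^4\frac{n\gamma_q\dot p_q}{q}+O(n\tau^5)
=O\big(n^{1/10}\tau+n\tau^5\big)=o(1). \qed$$

\section{Proof of the main result}\label{sec:proof}

Let $W$ be an independent GUE matrix with entries of variance $1/n$, and let $\mathrm{sc}_t$
be the semicircle law of variance $t$.

\subsection{Matrices with a Gaussian component}
The following lemma is a standard steepest descent computation, compare
\cite{TW,CP,EKS}. We prove it in the form that we need.

\begin{lemma}\label{lem:gue}
Fix $t>0$. Let $D=D_n$ be deterministic Hermitian matrices of bounded norm with
$\mu_D\to\rho$, and let $u_n\to u_*$ be real. Suppose that a fixed disc around $u_*$
contains no eigenvalue of $D$, and that on this disc, with $v=z-u_n$,
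\begin{equation}\label{eq:phase}
z-y_n+tG_D(z)=\sigma_n'\sqrt{\frac\kappa n}\,\frac vt-\kappa_n\frac{v^3}{t^3}
+O\big(|v|^4+n^{-9/10}\big),
\end{equation}
where $\sigma_n'\to\sigma$ and $\kappa_n\to\kappa$. Then the eigenvalues of $D+\sqrt tW$, centred at
$y_n$ and divided by $\eta_n$, converge to the Pearcey process with parameter $\sigma$.
\end{lemma}
\begin{proof}
Put $S_n(z)=(z-y_n)^2/(2t)+\int\log(z-\lambda)\,d\mu_D(\lambda)$. By \cite{BH,Joh}, the rescaled
eigenvalues are determinantal, with kernel conjugate to
$$\frac{n\eta_n}{t(2\pi\ii)^2}\oint dz\int_{u_n+\ii\R}dw\
\frac{e^{nS_n(w)-nS_n(z)+n\eta_n[x(z-u_n)-x'(w-u_n)]/t}}{w-z}.$$
The $z$-contour consists of two positively oriented loops, which surround the
eigenvalues of $D$ on either side of the line.

The left side of \eqref{eq:phase} is $tS_n'$. So for $v=t(n\kappa)^{-1/4}\zeta$,
$$n\big(S_n(u_n+v)-S_n(u_n)\big)=\frac{\sigma_n'\zeta^2}2-\frac{\kappa_n\zeta^4}{4\kappa}
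+O\big(|v||\zeta|^4+n^{-3/20}|\zeta|\big).$$
Let the loops meet at $u_n$ along segments with directions close to $\pm\pi/3$ and
$\pm2\pi/3$. By dominated convergence, a small fixed disc contributes
\eqref{eq:pearcey} in the limit, after rotating the rays.

Let $S$ be the limit of $S_n$. The convergence of $\Re S_n$ is uniform on compact sets
which avoid the real axis or stay away from the spectra, and the terms in $x,x'$ are
$O(n^{1/4}(1+|z|+|w|))$. So it remains to find contours on which, outside the disc,
$\Re S(w)\leq\Re S(u_*)-c$ and $\Re S(z)\geq\Re S(u_*)+c$.

We have $S''(u_*)=0$, that is, $t\int(u_*-\lambda)^{-2}d\rho=1$. Hence, for $b>0$,
$$\frac d{db}\Re S(u_*+\ii b)=-b\Big(\frac1t-\int\frac{d\rho(\lambda)}{(u_*-\lambda)^2+b^2}\Big)<0.$$
The decay is quadratic at infinity, uniformly in $n$. This settles the $w$-contour.

By \cite{Bia97}, the map $H(z)=z+tG_\rho(z)$ is a conformal bijection from
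$\{z\in\C^+:H(z)\in\C^+\}$ onto $\C^+$. On this domain $t\int|z-\lambda|^{-2}d\rho<1$, so the
inverse map $\omega$ has $\Re\omega'>0$. Along $z=\omega(y+\ii\epsilon)$, with $0<\epsilon\leq1$, the
imaginary part is bounded and
$$\frac d{dy}\Big(\Re S(z)+\frac\epsilon t\Im z\Big)=\frac{y-y_*}t\Re\omega'.$$
Fix a small $r>0$. Since $H(u_*+v)=y_*-\kappa v^3/t^3+O(v^4)$, the points
$\omega(y_*\pm r+\ii\epsilon)$ lie, for small $\epsilon$, in directions close to $\pi/3$ and $2\pi/3$
from $u_*$. There $\Re S\geq\Re S(u_*)+2c$, with $c$ independent of $\epsilon$. For small $\epsilon$
we therefore have $\Re S\geq\Re S(u_*)+c$ on both arcs $|y-y_*|\geq r$. Join these arcs to
$u_n$ by segments, close them far away by vertical segments, and reflect in the real
axis. This gives the loops.

The kernels thus converge locally uniformly, and so the point processes converge.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
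We may pass to subsequences. Fix a small $t>0$.

\emph{Matching four moments.} Let $A^c$ be obtained by applying $T_c$ to the spectrum of
$A$, in the coordinate $\xi$. Convolution with $\mathrm{sc}_t$ moves quantiles by at most
$2\sqrt t$. So the continuous map
$$c\longmapsto\big(p_q(\mu_{A^c}\boxplus\mathrm{sc}_t)-p_q(\mu_A)\big)_{q\leq4}$$
equals a uniformly invertible linear map, up to an error $O(\sqrt t+|c|^2)$. By Brouwer's
theorem it vanishes at some $c=c_n=O(\sqrt t)$. Put $A'=A^{c_n}$ and
$\tilde\mu=\mu_{A'}\boxplus\mathrm{sc}_t$. We may assume that $c_n$ converges. Then $\mu_{A'}$
converges to a measure $\alpha'$, and the spectrum of $A'$ converges to $\supp\alpha'$.

Let $\tilde a$ be the spectrum of $A'+\sqrt tW$. With probability tending to one it is within
$O(\sqrt t)$ of the spectrum of $A$, by Weyl's inequality. Moreover
$d_K(\mu_W,\mathrm{sc}_1)\prec1/n$ by \cite{EYY}. Corollary~\ref{cor:sum}, applied conditionally on
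the spectrum of $W$, and (F2) give $d_K(\mu_{\tilde a},\tilde\mu)\prec1/n$. So, for small $t$,
Proposition~\ref{prop:four} applies to $\tilde a$ with probability tending to one.

The values of $\mathcal L$, over all $f$, determine convergence in law. By unitary invariance,
it now suffices to prove the theorem for
$$D+\sqrt tW,\qquad D=A'+UBU^*.$$

\emph{The matrix $D$.} On a fixed lower half-disc around $g_n$ we have
$\Im K_{A'}(g)\geq c|\Im g|$. The inverse Cauchy transform of $\mathrm{sc}_t$ is $1/g+tg$. For
small $t$, (F1) therefore gives $R_{\tilde\mu}(g)=R_{A'}(g)+tg$. By \eqref{eq:jets} with $\delta=0$,
$$L_n(g):=R_{A'}(g)+K_B(g)=K_n(g)-tg+O(|g-g_n|^4).$$
Since $L_n'(g_n)\to-t$, the map $L_n$ is injective on a fixed disc and sends its lower half
into $\C^+$. By (F1), its inverse is $G_{\mu_{A'}\boxplus\mu_B}$ on a fixed disc around
$u_n=y_n-tg_n$. This inverse is real on the real axis. So $\mu_{A'}\boxplus\mu_B$ has no mass
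there, and neither has its limit $\rho=\alpha'\boxplus\beta$. By (F3), with probability tending to
one, $D$ has no eigenvalue in a smaller fixed disc.

On this disc $G_D-G_{\mu_{A'}\boxplus\mu_B}$ is analytic. By Corollary~\ref{cor:sum} it is
$O(n^{-9/10}/|\Im z|)$, with overwhelming probability. Multiply it by the quadratic
polynomial which vanishes at the two real points of the boundary circle. The maximum
principle shows that the difference is $O(n^{-9/10})$ on a still smaller disc. For $z=L_n(g)$
we conclude that
$$z-y_n+tG_D(z)=K_n(g)-y_n+O\big(|g-g_n|^4+n^{-9/10}\big).$$
Finally,
$$K_n(g_n+u)-y_n=-\sigma_n\sqrt{\kappa/n}\,u+\tfrac16K_n'''(g_n)u^3+O(u^4),$$
and $u=g-g_n$ equals $-(1+o(1))v/t+O(v^2)$, where $v=z-u_n$. This is \eqref{eq:phase}.
Lemma~\ref{lem:gue}, applied conditionally on $D$, completes the proof. \qed

\section{Scope of the result}\label{sec:scope}

We first give an example. Let $n$ be even and let $B$ have eigenvalues $\pm1$, each with
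multiplicity $n/2$. Let $\alpha$ be any symmetric, compactly supported measure of variance $1$
with at least four points in its support. Take $\omega_\alpha=\infty$ and $\omega_\beta=0$. Then
$$K_\beta(g)=-g+g^3+O(g^5),\qquad R_\alpha(g)=g+\Big(\int x^4d\alpha-2\Big)g^3+O(g^5).$$
So there is a regular cusp at $0$, with $\kappa=\int x^4d\alpha-1>0$. If the spectrum of $A$ is
symmetric and has variance $1-\sigma\sqrt{\kappa/n}+o(n^{-1/2})$, then $y_n=0$ and $\sigma_n\to\sigma$.
Every Pearcey process therefore occurs. When $A$ has equally spaced eigenvalues in
$[-\sqrt3,\sqrt3]$, we get $\kappa=4/5$ and $\sigma=0$.

The hypothesis on four points is used only to match $p_1,\dots,p_4$. We expect that it can be
removed, but we have not proved this. We also do not treat zeros of the density at which
$\omega_\alpha$ or $\omega_\beta$ lies in the corresponding support. Finally, the proof of
Theorem~\ref{thm:maxmin} is specific to the unitary group, so the orthogonal model is not covered.

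\end{document}
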